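\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\sumflat{\sideset{}{^\flat}\sum}
\def\sumstar{\sideset{}{^*}\sum}
\def\bsa{\boldsymbol{\alpha}}
\def\bsb{\boldsymbol{\beta}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The sixth moment of Dirichlet $L$-functions]{A short proof of the sixth moment formula for Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent Mean values on the critical line have been a central theme in the theory of $L$-functions ever since Hardy and Littlewood found the mean square of $\zeta(\frac12+it)$, and Ingham its mean fourth power. For higher powers there are precise predictions. Conrey and Ghosh \cite{CG} conjectured the leading term of the sixth moment, and Keating and Snaith \cite{KS} used random matrices to do the same for all moments. The lower order terms, for $\zeta$ and for many families, were then predicted by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}. Diaconu, Goldfeld and Hoffstein \cite{DGH} showed how such formulae would follow from the continuation of certain multiple Dirichlet series.

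Our subject is the family of Dirichlet $L$-functions. For an even primitive character $\chi$ modulo $q>1$, the function
$$
\Lambda(\tfrac12+s,\chi)=\Big(\frac q\pi\Big)^{s/2}\Gamma\Big(\frac14+\frac s2\Big)L(\tfrac12+s,\chi)
$$
is entire, and $\Lambda(\frac12+s,\chi)=\epsilon_\chi\Lambda(\frac12-s,\overline\chi)$ with $|\epsilon_\chi|=1$. A star on a sum restricts it to primitive characters, and a flat to even primitive characters. Modulo $q$ there are $\phi^*(q)$ of the former and $\phi^\flat(q)$ of the latter.

Huxley \cite{Hux} bounded the sixth moment over all conductors $q\le Q$ by means of the large sieve. Conrey, Iwaniec and Soundararajan \cite{CIS}, including a short average along the critical line, proved the full asymptotic formula predicted in \cite{CFKRS} with an error $O(Q^{19/10+\epsilon})$. We give a short proof of their theorem, which also reduces the error to $O(Q^{7/4+\epsilon})$. The theorem involves six shifts and is stated in \S2. Without shifts it takes the following form.

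\begin{corollary}\label{cor}
Let $\Psi$ be smooth and supported in $[1,2]$. There is a polynomial $\mathcal P_\Psi$ of degree at most $9$ such that, for $Q\ge2$,
$$
\sum_q\Psi\Big(\frac qQ\Big)\sumflat_{\chi\bmod q}\int_{-\infty}^\infty|\Lambda(\tfrac12+it,\chi)|^6\,dt
=Q^2\mathcal P_\Psi(\log Q)+O(Q^{7/4+\epsilon}).
$$
\end{corollary}

The method of \cite{CIS} is the asymptotic large sieve (see also \cite{CIS2}). It begins with an approximate functional equation for the product of six $L$-functions, and divides the off-diagonal terms into two ranges. Each range yields a large term, and these partly cancel. What is left is evaluated by a triple Mellin transform, and matched with the prediction through identities for gamma functions and Euler products. Later work builds on this method. Baluyot and Turnage-Butterbaugh \cite{BT} extend it to approximations of higher twisted moments, assuming the Lindel\"of hypothesis. Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} combine it with spectral theory to remove the integral over $t$, with a smaller power saving. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} refine it to reach the exponent $7/4$ for twists of a cusp form on $\mathrm{PGL}(3)$, where no off-diagonal main terms occur.

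We need none of the steps just listed. In particular, we never compute an off-diagonal main term. We move the $L$-functions to a variable point $s$, and sum the off-diagonal terms against $q^{-w}$. Apart from explicit poles, the large sieve continues this series to $\re s>\frac12$, $\re w>2$. The identity
$$
\sum_{h\mid k}h^{1-w}=k^{1-w}\sum_{h\mid k}h^{w-1}
$$
allows the same estimate to be used when $\re w<0$, and convexity fills in the region between. A second appeal to convexity, using the functional equation, brings us back to $s=\frac12$. We learn from this only \emph{where} the off-diagonal poles can lie, but that is enough. The moment is symmetric in the six shifts, and each of its twenty poles is the diagonal pole for some ordering of them.

Several of these ideas are borrowed. From \cite{CIS} come the passage to the complementary divisor, the use of the large sieve on both sides of it, and the use of the $t$-integral to keep the two summation variables comparable. Continuing a series by Bochner's tube theorem, and moving its poles by functional equations, are standard for multiple Dirichlet series \cite{DGH}. Closest to our point of view are Baluyot and \v Cech \cite{BC}. They introduced the multiple Dirichlet series of this family (without the $t$-integral), matched the images of its diagonal pole with the terms predicted in \cite{CFKRS}, and deduced the moment formula from a conjectured continuation. What we add is an unconditional continuation for the integrated sixth moment, obtained by treating the complementary divisor as one more functional equation.

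\section{The shifted moment}

\noindent Let $\bsa=(\alpha_1,\alpha_2,\alpha_3)$ and $\bsb=(\beta_1,\beta_2,\beta_3)$, and write $(z_1,\dots,z_6)=(\bsa,\bsb)$. Suppose that $|\re z_j|\le A<\frac14$. The functional equation gives
\begin{equation}\label{sym}
\Lambda(\chi;\bsa,\bsb):=\prod_{j=1}^3\Lambda(\tfrac12+\alpha_j,\chi)\Lambda(\tfrac12-\beta_j,\overline\chi)
=\epsilon_\chi^{-3}\prod_{j=1}^6\Lambda(\tfrac12+z_j,\chi),
\end{equation}
so this product is a symmetric function of all six shifts.

To describe its predicted mean value, put
$$
\delta=\frac12\sum_{j=1}^3(\alpha_j-\beta_j),\qquad
G(u,v)=\prod_{j=1}^3\Gamma\Big(\frac{u+\alpha_j}2\Big)\Gamma\Big(\frac{v-\beta_j}2\Big),
$$
and let $a(n)$ and $b(n)$ be the coefficients of $\prod_j\zeta(s+\alpha_j)$ and $\prod_j\zeta(s-\beta_j)$. Set
$$
\mathcal B_p(s)=\sum_{k\ge0}\frac{a(p^k)b(p^k)}{p^{2ks}},\qquad
\mathcal Z(s)=\prod_{j,l=1}^3\zeta(2s+\alpha_j-\beta_l),
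$$
and let $\mathcal Z_p$ be the Euler factor of $\mathcal Z$ at $p$. The series $\mathcal B_p$ and $\mathcal Z_p$ both begin $1+a(p)b(p)p^{-2s}$. Hence for $\re s>\frac14+A$ we have
\begin{equation}\label{local}
\mathcal B_p\mathcal Z_p^{-1}=1+O(p^{4A-4\re s}),\qquad \mathcal Z_p^{-1}=1+O(p^{2A-2\re s}),
\end{equation}
and the product
$$
\mathcal A_q(s)=\prod_{p\nmid q}\mathcal B_p(s)\mathcal Z_p(s)^{-1}\prod_{p\mid q}\mathcal Z_p(s)^{-1}
$$
converges absolutely. Thus $\mathcal Z(s)\mathcal A_q(s)$ continues the diagonal sum $\sum_{(n,q)=1}a(n)b(n)n^{-2s}$.

The letter $S$ will denote one of the twenty three-element subsets of $\{1,\dots,6\}$. A subscript $S$ means that $\bsa$ is to be replaced by $(z_j)_{j\in S}$ and $\bsb$ by $(z_j)_{j\notin S}$. Define
$$
\mathcal Q(q;\bsa,\bsb)=\Big(\frac q\pi\Big)^\delta G(\tfrac12,\tfrac12)\mathcal Z(\tfrac12)\mathcal A_q(\tfrac12),
\qquad \widetilde{\mathcal Q}=\sum_S\mathcal Q_S.
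$$
The function $\widetilde{\mathcal Q}$ is symmetric, and it is holomorphic in the shifts. Indeed, its product with $\prod_{i<j}(z_i-z_j)$ is holomorphic and alternating, and so vanishes whenever two shifts coincide.

The prediction of \cite{CFKRS} is that $\Lambda(\chi;\bsa,\bsb)$ has mean value close to $\widetilde{\mathcal Q}(q;\bsa,\bsb)$ over the even primitive characters modulo $q$. Below, $\bsa+it$ means that $it$ is added to each coordinate.

\begin{theorem}\label{main}
Let $\Psi$ be smooth and supported in $[1,2]$, and let $\epsilon>0$. For $Q\ge2$, and uniformly for $(\bsa,\bsb)$ in a neighbourhood of the origin depending only on $\epsilon$,
\begin{multline*}
\sum_q\Psi\Big(\frac qQ\Big)\int_{-\infty}^\infty\ \sumflat_{\chi\bmod q}\Lambda(\chi;\bsa+it,\bsb+it)\,dt\\
=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\int_{-\infty}^\infty\widetilde{\mathcal Q}(q;\bsa+it,\bsb+it)\,dt+O(Q^{7/4+\epsilon}).
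\end{multline*}
\end{theorem}

For large $Q$ this covers all shifts that are $O(1/\log Q)$, and so it contains Theorem 1 of \cite{CIS}.

Fix $0<\eta<10^{-3}$. We call the shifts \emph{separated} if their absolute values are $\eta/2,\eta/4,\dots,\eta/64$ in some order. A nonempty signed sum of distinct shifts then has absolute value between $\eta/64$ and $\eta$. In particular $|z_i-z_j|\ge\eta/64$ for $i\ne j$, and the twenty numbers $\delta_S$ are distinct and satisfy $|\delta_S|\le\eta/2$. Also $a(n),b(n)\ll n^\eta$. We assume that the shifts are separated until \S8, where the maximum principle removes this restriction. Implied constants, and an exponent $K$ which may change from line to line, are allowed to depend on $\eta$ but not on the shifts.

\section{Convexity and the large sieve}

\noindent Let $\Omega\subset\mathbb R^n$ be bounded and open. We say that $f$ is \emph{tame over} $\Omega$ if it is holomorphic in the tube $\Omega+i\mathbb R^n$ and satisfies $f(\mathbf s)\ll(1+|\mathbf s|)^K$ there. Bochner's theorem (\cite{Boc}, or \cite[Theorem 2.5.10]{Hor}) states that a function holomorphic in a tube with connected base extends holomorphically to the convex hull of the tube. It is well known that bounds extend too; see for example \cite[Appendix C]{Cec}.

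\begin{lemma}\label{tube}
If $\Omega$ is connected, a function tame over $\Omega$ extends to a function tame over the convex hull of $\Omega$.
\end{lemma}

\begin{proof}
After dividing by $\prod_j(s_j+R)^K$ with $R$ large, we may assume that $|f|\le B$ in the tube. If $|x|>B$, then Bochner's theorem extends both $f$ and $1/(f-x)$. So the extension of $f$ omits the value $x$, and is again bounded by $B$.
\end{proof}

The only mean value estimate that we need is a standard upper bound of Huxley's type. Let $I=[\frac12+\eta,0.95]\cup[1.05,10]$, and put
$$
\mathcal L(c)=1+\frac1{\phi(c)}\sum_{\psi\bmod c}\ \sup_{x\in I}\int_{-\infty}^\infty|L(x+it,\psi)|^6\frac{dt}{1+t^2}.
$$

\begin{lemma}\label{sieve}
The series $\sum_{c\ge1}\mathcal L(c)c^{-1-\eta}$ converges.
\end{lemma}

\begin{proof}
Gallagher's form of the large sieve \cite{Gal} states that, for $C,T\ge1$,
$$
\sum_{q\le C}\ \sumstar_{\chi\bmod q}\int_{-T}^T\Big|\sum_{n\le N}x_n\chi(n)n^{-it}\Big|^2dt\ll(C^2T+N)\sum_{n\le N}|x_n|^2.
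$$
Let $\chi$ be primitive modulo $q\le C$, and let $|t|\le T$. The approximate functional equation for a single $L$-function \cite[Theorem 5.3]{IK} gives
$$
L(\tfrac12+it,\chi)\ll1+\Big|\sum_{n\ge1}\frac{\chi(n)}{n^{1/2+it}}\int_{(1)}\gamma(\xi)n^{-\xi}e^{\xi^2}\frac{d\xi}\xi\Big|.
$$
Here $\gamma(\xi)$ is $(q/\pi)^{\xi/2}$ times a quotient of gamma functions, and is $\ll(CT)^{\re\xi/2}e^{|\xi|}$ on each fixed line with $\re\xi>0$. Put $X=(CT)^{1/2+\epsilon}$. We move the line far to the right when $n>X$, and to $\re\xi=\epsilon$ otherwise. By H\"older's inequality,
$$
|L(\tfrac12+it,\chi)|^6\ll_\epsilon1+(CT)^{3\epsilon}\int_{-\infty}^\infty\Big|\sum_{n\le X}\frac{\chi(n)}{n^{1/2+\epsilon+it+iy}}\Big|^6e^{-y^2/2}\,dy.
$$
Applying the large sieve to the cube of this polynomial, and renaming $\epsilon$, we get
$$
\sum_{q\le C}\ \sumstar_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,\chi)|^6dt\ll_\epsilon C^{2+\epsilon}T^{3/2+\epsilon}.
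$$
Hence the numbers $m(\chi)=1+\int|L(\frac12+it,\chi)|^6(1+t^2)^{-1}dt$, summed over primitive $\chi$ of conductor at most $C$, give $O_\epsilon(C^{2+\epsilon})$.

Now let $u=x+it$ with $x\in I$. Cauchy's formula for $(1-1/\xi)^6L(\xi,\chi)^6e^{(\xi-u)^2}$ in the strip $\frac12\le\re\xi\le11$ shows that
$$
|L(u,\chi)|^6\ll1+\int_{-\infty}^\infty|L(\tfrac12+iy,\chi)|^6e^{-(y-t)^2}dy.
$$
If $\chi$ induces $\psi\bmod c$, then $|L(u,\psi)|\le\tau(c)|L(u,\chi)|$, where $\tau$ is the divisor function. So the supremum in $\mathcal L(c)$ is $\ll\tau(c)^6m(\chi)$. Summing first over the multiples $c$ of each conductor $q$, we bound our series by a constant times $\sum_qq^{-2-\eta/2}\sum^*_{\chi\bmod q}m(\chi)$, which converges.
\end{proof}

\section{Separating the diagonal}

\noindent From now on we write $\sigma=\re s$ and $\omega=\re w$, and we set
$$
\theta=3s-\tfrac32+\delta,\qquad P(x)=\prod_{j,l=1}^3(x+\alpha_j-\beta_l).
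$$
For $\frac14+\eta<\sigma<5$ and real $y$, define
$$
V_s(y)=\int_{-\infty}^\infty G(s+it,s-it)e^{-ity}\,dt.
$$
By Stirling's formula, $G(u,v)\ll e^{-|u|-|v|}$ when $\re u$ and $\re v$ lie in $[\eta,10]$. Moving the path to $\re(it)=\pm(\sigma-\eta)$, according to the sign of $y$, we find that
\begin{equation}\label{V}
V_s^{(j)}(y)\ll e^{-(\sigma-\eta)|y|}\qquad(j=0,1,2).
\end{equation}
This decay is what the integration over $t$ provides.

For the same $s$, and for $q\ge2$, put
\begin{align*}
\mathcal M(q;s)&=\sumflat_{\chi\bmod q}\int_{-\infty}^\infty\prod_{j=1}^3\Lambda(s+it+\alpha_j,\chi)\Lambda(s-it-\beta_j,\overline\chi)\,dt,\\
\mathcal D(q;s)&=\phi^\flat(q)(q/\pi)^\theta V_s(0)\mathcal Z(s)\mathcal A_q(s).
\end{align*}
Theorem \ref{main} compares the averages of $\mathcal M(q;\frac12)$ and $\sum_S\mathcal D_S(q;\frac12)$. When $\sigma>4$ we may expand the $L$-functions to get
\begin{equation}\label{expand}
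\mathcal M(q;s)=\Big(\frac q\pi\Big)^\theta\sum_{m,n\ge1}\frac{a(m)b(n)}{(mn)^s}V_s\Big(\log\frac mn\Big)\sumflat_{\chi\bmod q}\chi(m)\overline\chi(n),
\end{equation}
and $\mathcal D(q;s)$ is the contribution of $m=n$. For $(mn,q)=1$, orthogonality and M\"obius inversion give
\begin{equation}\label{orth}
\sumflat_{\chi\bmod q}\chi(m)\overline\chi(n)=\frac12\sum_\pm\sum_{\substack{dr=q\\ r\mid m\pm n}}\mu(d)\phi(r).
\end{equation}
In particular $\phi^\flat(q)=\frac12\phi^*(q)+O(1)$.

We have the trivial bound $L(u,\chi)\ll q|u|$ for $\re u\ge\frac15$, and \eqref{local} gives $\mathcal A_q(s)\ll q^\eta$. So throughout $\frac14+\eta<\sigma<5$ the functions $\mathcal M(q;s)$ and $P(2s-1)\mathcal D(q;s)$ are holomorphic, with
\begin{equation}\label{trivial}
\mathcal M(q;s)\ll q^{7+\re\theta},\qquad P(2s-1)\mathcal D(q;s)\ll q^{1+\eta+\re\theta}(1+|s|)^K.
\end{equation}

\begin{lemma}\label{diag}
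The function $(w-2-\delta)\sum_{q\ge2}\mathcal D(q;\frac12)q^{-w}$ extends to a function tame over $1.7<\omega<11$.
\end{lemma}

\begin{proof}
The function $\phi^*$ is multiplicative, with $\phi^*(p)=p-2$. By \eqref{local}, for $\omega>\frac53$ the Euler factor of $\sum_q\phi^*(q)\mathcal A_q(\frac12)q^{-w}$ is
$$
\mathcal Z_p(\tfrac12)^{-1}\Big(\mathcal B_p(\tfrac12)+\sum_{k\ge1}\frac{\phi^*(p^k)}{p^{kw}}\Big)=1+p^{1-w}+O(p^{-4/3}).
$$
So this series equals $\zeta(w-1)U(w)$, where the Euler product $U$ is holomorphic and bounded for $\omega>\frac53$. Replacing $\phi^*$ by $2\phi^\flat$ and dropping $q=1$ changes it by a bounded holomorphic function. It remains to replace $w$ by $w-\delta$, and to multiply by $\frac12\pi^{-\delta}V_{1/2}(0)\mathcal Z(\frac12)\ll1$.
\end{proof}

We collect the off-diagonal terms in the series
$$
\mathcal O(s,w)=\sum_{q\ge2}\Big(\frac q\pi\Big)^{-\theta}\frac{\mathcal M(q;s)-\mathcal D(q;s)}{q^w},
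$$
which by \eqref{trivial} is holomorphic for $\frac12+2\eta<\sigma<5$ and $\omega>9$. The next two sections continue it in $w$.

\section{Continuing a congruence sum}

\noindent Let $c,d,g$ be positive integers with $(d,g)=1$. Suppose either that $\nu=0$, or that $\nu$ is a complex variable with $1+\eta<\re\nu<2$. For $4<\sigma<5$ define the absolutely convergent sum
$$
\mathcal T(s,\nu;c,d,g)=\frac12\sum_\pm\sum_{\substack{M\ne N,\ \ c\mid M\pm N\\ (M,N)=(MN,d)=1}}
\frac{a(gM)b(gN)}{(MN)^s}V_s\Big(\log\frac MN\Big)|M\pm N|^\nu.
$$

\begin{proposition}\label{cong}
Put $\rho=s-\nu/2$. The function $P(2\rho-2)\mathcal T(s,\nu;c,d,g)$ extends holomorphically to the region $\sigma<5$, $\re\rho>\frac12+2\eta$, where it is
$$
\ll\mathcal L(c)\,d^\eta g^{3\eta}(1+|s|+|\nu|)^K.
$$
\end{proposition}

\begin{proof}
We treat each sign separately. Put $W(y)=V_s(y)|e^{y/2}\pm e^{-y/2}|^\nu$, with $W=V_s$ when $\nu=0$. The summand is then $a(gM)b(gN)(MN)^{-\rho}W(\log(M/N))$. We may drop the condition $M\ne N$, since this adds at most the term $M=N=1$, which is holomorphic and $O(g^{2\eta})$.

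By our assumption on $\nu$, the function $W'$ is absolutely continuous, and \eqref{V} gives
$$
W^{(j)}(y)\ll(1+|\nu|)^2(1+|y|^{\eta-1})e^{-(\re\rho-\eta)|y|}\qquad(j=0,1,2).
$$
Therefore $\widehat W(\xi)=\int W(y)e^{\xi y}dy$ is holomorphic in all its variables for $|\re\xi|<\re\rho-\eta$. Write $u=\rho+\xi$ and $v=\rho-\xi$. Two integrations by parts show that
\begin{equation}\label{What}
\widehat W(\xi)\ll\frac{(1+|\nu|)^2}{(1+|\xi|)^2}\qquad\text{if }\re u,\ \re v\ge2\eta.
\end{equation}

For a character $\psi\bmod c$, define $F_\psi$ and $H_\psi$ by
\begin{align*}
F_\psi(u,v)&=\sum_{(M,N)=(MN,d)=1}\frac{a(gM)b(gN)\psi(M)\overline\psi(N)}{M^uN^v}\\
&=H_\psi(u,v)\prod_{j=1}^3L(u+\alpha_j,\psi)L(v-\beta_j,\overline\psi).
\end{align*}
Suppose that $\re u,\re v>2\eta$ and $\re(u+v)>1+2\eta$. Let $X_p$ and $Y_p$ be the Euler factors of $\prod_jL(u+\alpha_j,\psi)$ and $\prod_jL(v-\beta_j,\overline\psi)$. At a prime $p\nmid dg$, the factor of $H_\psi$ is
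$$
\frac{X_p+Y_p-1}{X_pY_p}=1-(1-X_p^{-1})(1-Y_p^{-1})=1+O(p^{-1-\eta}).
$$
At a prime $p\mid dg$ with $p^e\,\|\,g$, it is $O(p^{2e\eta})$, because $a(n),b(n)\ll n^\eta$. So in this region $H_\psi$ is holomorphic and $O(d^\eta g^{3\eta})$.

Since $(M,N)=1$, the condition $c\mid M\pm N$ forces $(MN,c)=1$ and can be detected by characters. By Fourier inversion, for $\sigma>4$ our sum over $M$ and $N$ equals
$$
\frac1{\phi(c)}\sum_{\psi\bmod c}\psi(\mp1)J_\psi(\re\rho),\qquad
J_\psi(x)=\frac1{2\pi i}\int_{(x)}\widehat W(u-\rho)F_\psi(u,2\rho-u)\,du.
$$
We continue this by moving the line twice. Both moves take place within $\re u,\re v\ge0.6$, where the convexity bound gives $F_\psi\ll_{c,d,g,\rho}|\xi|^{3/2}$ for large $|\xi|$. They are therefore justified by \eqref{What}. Residues occur only for the principal character $\psi_0$.

First move to $\re u=0.6$, which replaces $J_\psi(\re\rho)$ by
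\begin{equation}\label{first}
J_\psi(0.6)+\sum_j\Res_{u=1-\alpha_j}.
\end{equation}
We use this expression for all $\re\rho>0.85$. When $0.85<\re\rho<0.9$, move back to $\re u=\re\rho$, so that \eqref{first} becomes
\begin{equation}\label{second}
J_\psi(\re\rho)+\sum_j\Res_{u=1-\alpha_j}-\sum_l\Res_{u=2\rho-1-\beta_l}.
\end{equation}
We use this for $\frac12+2\eta<\re\rho<0.9$. It remains to check that each term, after multiplication by $P(2\rho-2)$, is holomorphic and suitably bounded in its range.

In both integrals, the arguments of the six $L$-functions have real parts in $I$. We bound their product by the sum of the sixth powers of their absolute values, and use \eqref{What} together with $1+|u|+|v|\ll(1+|\rho|)(1+|\xi|)$. Even with absolute values inside the integrals, this gives
$$
\frac1{\phi(c)}\sum_\psi|J_\psi|\ll\mathcal L(c)\,d^\eta g^{3\eta}(1+|\nu|)^2(1+|\rho|)^2.
$$
Take $u$ as the variable of integration in \eqref{first}, and $\xi$ in \eqref{second}. The paths are then fixed, and the integrals are holomorphic by Vitali's theorem.

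The pole at $u=1-\alpha_j$ is simple. There $v=2\rho-1+\alpha_j$ has $\re v>3\eta$, and the residue is
$$
\widehat W(u-\rho)H_{\psi_0}(u,v)\frac{\phi(c)}c\prod_{i\ne j}L(1+\alpha_i-\alpha_j,\psi_0)\prod_lL(2\rho-1+\alpha_j-\beta_l,\psi_0).
$$
Multiplication by $P(2\rho-2)$ removes its poles. As the shifts are separated, the result is $\ll\tau(c)^5d^\eta g^{3\eta}(1+|s|+|\nu|)^K$, which suffices since $\tau(c)^5\ll\phi(c)$. The residues at $v=1+\beta_l$ have the same form with the roles of $u$ and $v$ exchanged.
\end{proof}

\section{Continuing $\mathcal O(s,w)$: the complementary divisor}

\begin{proposition}\label{off}
The function $P(2s-2)P(2s+w-3)\mathcal O(s,w)$ extends to a function tame over the region
\begin{equation}\label{region}
\tfrac12+2\eta<\sigma<5,\qquad1+2\eta<\omega<20,\qquad4\sigma+\omega>4+10\eta.
\end{equation}
\end{proposition}

\begin{proof}
Start with $\sigma>4$ and $\omega>9$, and insert \eqref{orth} into \eqref{expand}. Write $m=gM$ and $n=gN$ with $(M,N)=1$. The conditions $(r,mn)=1$ and $r\mid m\pm n$ together are equivalent to $(r,g)=1$ and $r\mid M\pm N$. Moreover
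$$
\sum_{\ell h=r}\mu(\ell)\,(\ell,g)\,h=r\prod_{p\mid r}\Big(1-\frac{(p,g)}p\Big),
$$
which is $\phi(r)$ if $(r,g)=1$ and is zero otherwise. Therefore
\begin{equation}\label{OY}
\mathcal O(s,w)=\mathcal Y(s,w,w)-\sum_{g\ge1}g^{-2s}\mathcal T(s,0;1,1,g),
\end{equation}
where the last sum removes the term $q=1$, and
\begin{equation}\label{Y1}
\mathcal Y(s,w,\lambda)=\sum_{\substack{d,g,\ell,h\ge1\\(d,g)=1}}\frac{\mu(d)\mu(\ell)(\ell,g)}{(d\ell)^\lambda g^{2s}}\,h^{1-w}\,\mathcal T(s,0;\ell h,d,g).
\end{equation}
We have given $d$ and $\ell$ their own variable $\lambda$ so that their sums still converge when $\omega$ is negative. We keep $1+2\eta<\re\lambda<20$, and consider three regions for $(\sigma,\omega)$:
\begin{align*}
\Omega_0&:\quad 4<\sigma<5,&&-1<\omega<20,\\
\Omega_1&:\quad \tfrac12+2\eta<\sigma<5,&&2+2\eta<\omega<20,\\
\Omega_2&:\quad 1+2\eta-\tfrac\omega2<\sigma<5,&&-1<\omega<-2\eta.
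\end{align*}

Over $\Omega_0$, open the sum $\mathcal T$ and put $k=|M\pm N|$, so that $1\le k\le2MN$. Since $\ell h\mid k$, the sum over $\ell$ and $h$, taken with absolute values, is at most $\tau(k)^2k^2$. So the whole multiple series converges absolutely, and $\mathcal Y$ is holomorphic and bounded. Replacing $h$ by its complementary divisor $k/(\ell h)$, we obtain over $\Omega_0\cap\Omega_2$ the second expression
\begin{equation}\label{Y2}
\mathcal Y(s,w,\lambda)=\sum_{\substack{d,g,\ell,h\ge1\\(d,g)=1}}\frac{\mu(d)\mu(\ell)(\ell,g)}{(d\ell)^\lambda g^{2s}}\,(\ell h)^{w-1}\,\mathcal T(s,1-w;\ell h,d,g).
\end{equation}

Proposition \ref{cong} applies to every term of \eqref{Y1} over $\Omega_1$, with $2\rho-2=2s-2$. It also applies to every term of \eqref{Y2} over $\Omega_2$, with $2\rho-2=2s+w-3$. In both cases the series, multiplied by $P(2s-2)P(2s+w-3)$, is majorized by $O((1+|s|+|w|)^K)$ times
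$$
\sum_{d,g,\ell,h}\frac{(\ell,g)\,\mathcal L(\ell h)}{(dg)^{1+\eta}(\ell h)^{1+2\eta}}
\ll\sum_c\frac{\tau(c)^2\mathcal L(c)}{c^{1+2\eta}}\ll1.
$$
Here we used $\sum_g(\ell,g)g^{-1-\eta}\ll\tau(\ell)$, and then Lemma \ref{sieve}.

The regions $\Omega_1$ and $\Omega_2$ are disjoint, and each meets $\Omega_0$. So $P(2s-2)P(2s+w-3)\mathcal Y$ is tame over the connected set $(\Omega_0\cup\Omega_1\cup\Omega_2)\times(1+2\eta,20)$, and by Lemma \ref{tube} over its convex hull. The corner $(\frac12+2\eta,2+2\eta)$ of $\Omega_1$ and the corner $(1+3\eta,-2\eta)$ of $\Omega_2$ both lie on the line $4\sigma+\omega=4+10\eta$. Hence the convex hull of $\Omega_0\cup\Omega_1\cup\Omega_2$ contains \eqref{region}, and there we may put $\lambda=w$.

Finally, by Proposition \ref{cong}, the last sum in \eqref{OY} is tame over \eqref{region} after multiplication by $P(2s-2)$.
\end{proof}

\section{The main terms, by symmetry}

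\noindent We now consider the generating series of the error in Theorem \ref{main}, namely
$$
\mathcal E(w)=\sum_{q\ge2}\Big(\mathcal M(q;\tfrac12)-\sum_S\mathcal D_S(q;\tfrac12)\Big)q^{-w}\qquad(\omega>9).
$$
By \eqref{sym}, it is unchanged by any permutation of the six shifts.

\begin{proposition}\label{error}
The function $\mathcal E(w)$ extends to a function tame over $\frac74+13\eta<\omega<11$.
\end{proposition}

\begin{proof}
Let a dagger indicate that $\bsa$ and $\bsb$ have been interchanged. The functional equation gives $\mathcal M(q;s)=\mathcal M^\dagger(q;1-s)$. Put
\begin{align*}
\mathcal R(s,w)&=\sum_{q\ge2}\big(\mathcal M(q;s)-\mathcal D(q;s)-\mathcal D^\dagger(q;1-s)\big)q^{-w},\\
\Pi(s,w)&=P(2s-1)P(2s-2)P(w-s-\tfrac32-\delta),\\
f(s,w)&=\Pi(s,w)\,\Pi^\dagger(1-s,w)\,\mathcal R(s,w),
\end{align*}
so that $f(s,w)=f^\dagger(1-s,w)$. By \eqref{trivial}, $f$ is tame over the rectangle $\frac14+\eta<\sigma<\frac34-\eta$, $10<\omega<11$.

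Next consider the rectangle
\begin{equation}\label{leg}
\tfrac34-2\eta<\sigma<\tfrac34-\eta,\qquad\tfrac74+13\eta<\omega<11.
\end{equation}
Here we continue $\mathcal R$ by the identity
$$
\mathcal R(s,w)=\pi^{-\theta}\mathcal O(s,w-\theta)-\sum_{q\ge2}\mathcal D^\dagger(q;1-s)q^{-w}.
$$
The last series converges absolutely, since its coefficients are $\ll q^{1/2}(1+|s|)^K$ by \eqref{trivial}. Proposition \ref{off} applies to the first term, because $1+13\eta<\re(w-\theta)<11$ and
$$
4\sigma+\re(w-\theta)=\sigma+\omega+\tfrac32-\re\delta>4+10\eta.
$$
As $2s+(w-\theta)-3=w-s-\frac32-\delta$, the polynomial required there divides $\Pi$. Thus $f$ is tame over \eqref{leg}. The same holds for $f^\dagger$, so $f$ is also tame over the reflection of \eqref{leg} in the line $\sigma=\frac12$. The three rectangles form a connected set. By Lemma \ref{tube}, $f(\frac12,w)$ is tame over $\frac74+13\eta<\omega<11$.

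Now
$$
\Pi(\tfrac12,w)=P(0)P(-1)\prod_{j,l}\big(w-2-(\delta-\alpha_j+\beta_l)\big),
$$
and $|P(0)P(-1)|\gg1$ since the shifts are separated. The numbers $\delta-\alpha_j+\beta_l$ are the $\delta_S$ for the nine sets $S$ having two elements in $\{1,2,3\}$. In the same way $\Pi^\dagger(\frac12,w)$ accounts for the nine sets having one element in $\{1,2,3\}$. Call these eighteen sets \emph{mixed}. We have
$$
\mathcal E(w)=\mathcal R(\tfrac12,w)-\sum_{S\text{ mixed}}\ \sum_{q\ge2}\mathcal D_S(q;\tfrac12)q^{-w}.
$$
Applying Lemma \ref{diag} to each mixed $S$, we conclude that
\begin{equation}\label{poles}
\mathcal E(w)\prod_{S\text{ mixed}}(w-2-\delta_S)\quad\text{is tame over }\tfrac74+13\eta<\omega<11.
\end{equation}

So $\mathcal E$ is meromorphic in this strip, with poles at most at the points $2+\delta_S$ with $S$ mixed. As the twenty numbers $\delta_S$ are distinct, $\mathcal E$ is regular at $2+\delta_{\{1,2,3\}}$. Given any $S$, reorder the shifts so that those indexed by $S$ come first. They are still separated, and $\mathcal E$ has not changed. Hence $\mathcal E$ is regular at $2+\delta_S$, and so it has no poles at all.

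The required bound follows from \eqref{poles} when $|w-2|\ge\frac1{10}$, and from the maximum principle inside that disc.
\end{proof}

\section{End of the proof of Theorem \ref{main}}

\noindent Let $\Delta(\bsa,\bsb)$ be the left side of Theorem \ref{main} minus the main term. The Mellin transform $\widetilde\Psi(w)=\int_0^\infty\Psi(x)x^{w-1}dx$ is entire and decays rapidly in vertical strips. For separated shifts, Mellin inversion gives
$$
\Delta(\bsa,\bsb)=\frac1{2\pi i}\int_{(10)}\mathcal E(w)\widetilde\Psi(w)Q^w\,dw.
$$
By Proposition \ref{error} we may move the line to $\omega=\frac74+14\eta$, and so $\Delta\ll Q^{7/4+14\eta}$.

In particular this bound holds on the torus $|z_j|=2^{-j}\eta$ $(1\le j\le6)$. The integrands in Theorem \ref{main} are holomorphic in the shifts, as we saw in \S2. They are $O_q(e^{-|t|})$ on the torus, and hence on the polydisc $|z_j|\le2^{-j}\eta$. So $\Delta$ is continuous on this polydisc and holomorphic in its interior. By the maximum principle, $\Delta\ll Q^{7/4+14\eta}$ whenever all $|z_j|\le\eta/64$. Choosing $\eta\le\epsilon/14$ proves Theorem \ref{main}.

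To deduce Corollary \ref{cor}, note that for separated shifts the proof of Lemma \ref{diag} gives
$$
\sum_q\Psi\Big(\frac qQ\Big)\mathcal D(q;\tfrac12)=\mathcal C\,Q^{2+\delta}+O(Q^{7/4}),\qquad
\mathcal C=\tfrac12\pi^{-\delta}V_{1/2}(0)\mathcal Z(\tfrac12)U(2)\widetilde\Psi(2+\delta).
$$
The product $\mathcal C\prod_{j,l}(\alpha_j-\beta_l)$ is holomorphic in the shifts near the origin. Hence so is the symmetric sum $\sum_S\mathcal C_SQ^{2+\delta_S}$, by the argument of \S2. The maximum principle allows us to use this sum as the main term throughout the polydisc. On the line $z_j=jx$, each $\mathcal C_S$ has a pole of order at most $9$ at $x=0$. Taking constant terms in the Laurent expansions, we see that the value of the sum at the origin is $Q^2$ times a polynomial in $\log Q$ of degree at most $9$.

\end{document}
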